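\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,bm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{ytableau}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\AAA}{\mathcal{A}}
\newcommand{\DDD}{\mathcal{D}}
\newcommand{\MMM}{\mathcal{M}}
\newcommand{\OOO}{\mathcal{O}}
\newcommand{\SSS}{\mathcal{S}}
\newcommand{\UUU}{\mathcal{U}}
\newcommand{\WWW}{\mathcal{W}}
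\newcommand{\YYY}{\mathcal{Y}}
\newcommand{\ZZZ}{\mathcal{Z}}
\newcommand{\ST}{\mathcal{ST}}
\newcommand{\ccc}{\mathfrak{c}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\blam}{\bm{\lambda}}
\newcommand{\Der}{\mathrm{Der}}
\newcommand{\Hess}{\mathrm{Hess}}
\newcommand{\Col}{\mathrm{Col}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\lead}{\mathrm{lead}}
\newcommand{\bound}{\mathrm{cap}}

\begin{document}

\title[Hessenberg varieties of arbitrary matrices]
{Solomon--Terao algebras and Hessenberg varieties of arbitrary matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a complex $n \times n$ matrix and let $h$ be a Hessenberg function.
We determine the integral cohomology ring of the Hessenberg variety $\Hess(X,h)$, with no hypothesis on $X$ or $h$.
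It is the quotient of a ring of splines, which depends on $h$ and the multiplicities of the eigenvalues of $X$,
by an ideal of Solomon--Terao type which records the Jordan blocks.
We give closed formulas for generators of this ring and this ideal, and an explicit $\ZZ$-basis of the quotient.
The proof carries the deletion-restriction argument for `southwest arrangements' of
Angarone--Commins--Karn--Murai--Rhoades over to spaces of matrices equipped with generating vectors.
\end{abstract}

\maketitle

\section{Introduction}
\label{Introduction}

Fix a positive integer $n$, and write $[n] := \{1, \dots, n\}$ and $S := \ZZ[x_1, \dots, x_n]$.
A {\em Hessenberg function} is a weakly increasing map $h: [n] \to [n]$ such that $h(j) \geq j$ for all $j$.
Let $\Fl_n$ be the variety of complete flags $F_\bullet$ in $\CC^n$.
For any complex $n \times n$ matrix $X$, the {\em Hessenberg variety} \cite{DPS} is
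\begin{equation}
\Hess(X,h) := \{ F_\bullet \in \Fl_n \,:\, X F_j \subseteq F_{h(j)} \text{ for all } j \}.
\end{equation}
These varieties are often singular and reducible. They include Springer fibers, Peterson varieties, and permutohedral varieties.

Tymoczko \cite{TymPaving} paved $\Hess(X,h)$ by affine spaces and so found its cohomology groups for all $X$ and $h$.
The cup product has been worked out one family at a time; see \cite{AH} for a survey.
\begin{itemize}
\item For $X$ nilpotent and $h(j) = j$, De Concini--Procesi \cite{DP} and Tanisaki \cite{Tanisaki} presented the ring as a quotient
of a polynomial ring. Garsia and Procesi \cite{GP} studied a monomial basis.
\item For $X$ regular nilpotent, Abe--Harada--Horiguchi--Masuda \cite{AHHM} found a presentation over $\QQ$, and
Abe--Horiguchi--Masuda--Murai--Sato \cite{AHMMS} explained it using hyperplane arrangements.
A monomial basis appears in \cite{HHMPT}. Abe and Zeng \cite{AZ} treated the Peterson variety over $\ZZ$.
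\item For $X$ minimal nilpotent, there are presentations due to Abe--Crooks \cite{AC} and, very recently, Gaggero et al.\ \cite{GHN}.
\item For $X$ regular semisimple, Tymoczko \cite{TymGKM} described the ring by torus localization.
For $X$ regular, the ring with complex coefficients consists of the invariants of a Young subgroup in the regular semisimple ring;
see Brosnan--Chow \cite{BrC} and B\u{a}libanu--Crooks \cite{BC}.
\end{itemize}
Mbirika \cite{Mbirika} and Mbirika--Tymoczko \cite{MT} set out to extend the first item to other Hessenberg varieties.
The general problem is the following.

\begin{problem}
\label{prob:main}
Describe the ring $H^*(\Hess(X,h);\ZZ)$ for every matrix $X$ and every Hessenberg function $h$.
\end{problem}

A matrix with several eigenvalues and nontrivial Jordan blocks resists both of the usual approaches.
The Chern classes of the tautological line bundles fail to generate the ring already for $n = 3$ (Example~\ref{ex:mixed}),
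and $X$ need not commute with a torus whose fixed points are isolated.
We will solve Problem~\ref{prob:main}. The answer is phrased in the language of derivation modules.

Write $a \sim b$ and $b \sim a$ whenever $a < b \leq h(a)$, and let $\AAA_h$ be the arrangement of the hyperplanes $x_a = x_b$ for $a \sim b$.
A vector field $\sum_a \varphi(a) \partial_a$ is a derivation of $\AAA_h$ when $x_a - x_b$ divides $\varphi(a) - \varphi(b)$ for all $a \sim b$.
We replace the single marked vertex $a$ by a coloring of all the vertices.
For a sequence $\mu = (\mu_1, \dots, \mu_\ell)$ of nonnegative integers with sum $n$, let $\Col(\mu)$ be the set of maps
$\kappa: [n] \to [\ell]$ such that $K_c(\kappa) := \kappa^{-1}(c)$ has $\mu_c$ elements for each $c$. Set
\begin{equation}
\Der_\mu(h) := \{ \varphi: \Col(\mu) \to S \,:\, (x_a - x_b) \mid \varphi(\kappa) - \varphi(\kappa \circ (a\,b))
\text{ for all $\kappa$ and all $a \sim b$} \}.
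\end{equation}
Under pointwise operations, this module of splines is a graded $S$-algebra.
We have $\Der_{(n)}(h) = S$, and $\Der_{(1,n-1)}(h)$ is the derivation module of $\AAA_h$ over $\ZZ$.

A {\em Solomon--Terao ideal} \cite{AMMN, ACKMR} is the image of a derivation module under a linear map to the polynomial ring.
Our linear maps are as follows.
Given $c \in [\ell]$ and $0 \leq m \leq \mu_c$, let $\mu[c,m]$ be obtained from $\mu$ by replacing $\mu_c$ with the two entries $m, \mu_c - m$.
An element of $\Col(\mu[c,m])$ is the same as a pair $(\kappa,A)$, where $\kappa \in \Col(\mu)$ and $A$ is an $m$-element subset of $K_c(\kappa)$.
Writing $e_d(K)$ for the elementary symmetric polynomial of degree $d$ in $\{x_i : i \in K\}$, define the {\em transfer}
\begin{equation}
\ccc_{c,m,d}: \Der_{\mu[c,m]}(h) \longrightarrow \Der_\mu(h), \qquad
\ccc_{c,m,d}(\psi)(\kappa) := \sum_{\substack{A \, \subseteq \, K_c(\kappa) \\ |A| \, = \, m}} \psi(\kappa,A) \cdot e_d(K_c(\kappa) - A).
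\end{equation}
Matching $(\kappa,A)$ with $(\kappa \circ (a\,b), (a\,b)A)$ shows that $\ccc_{c,m,d}(\psi)$ satisfies the required congruences.
The transfer is $\Der_\mu(h)$-linear, so its image is an ideal.
For a partition $\lambda$ with conjugate $\lambda'$, put
\begin{equation}
t_m(\lambda) := \lambda'_1 + \cdots + \lambda'_m - m.
\end{equation}

\begin{defn}
\label{def:st}
Let $\blam = (\lambda^{(1)}, \dots, \lambda^{(\ell)})$ be a list of partitions with $|\lambda^{(c)}| = \mu_c$.
Let $\ccc_{\blam,h} \subseteq \Der_\mu(h)$ be the sum of the images of the transfers $\ccc_{c,m,d}$ with $d > t_m(\lambda^{(c)})$.
The {\em Solomon--Terao algebra} of $\blam$ and $h$ is
\begin{equation}
\ST(\blam,h) := \Der_\mu(h) / \ccc_{\blam,h}.
\end{equation}
\end{defn}

We say that $X$ has {\em Jordan type} $\blam$ if it has $\ell$ distinct eigenvalues $\omega_1, \dots, \omega_\ell$
and the Jordan blocks for $\omega_c$ have sizes given by $\lambda^{(c)}$.

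\begin{theorem}
\label{thm:main}
Let $X$ be any complex $n \times n$ matrix, of Jordan type $\blam$, and let $h$ be any Hessenberg function.
There is a degree-doubling ring isomorphism
\begin{equation*}
\ST(\blam,h) \cong H^*(\Hess(X,h);\ZZ)
\end{equation*}
which sends $x_i$ to $c_1(F_i/F_{i-1})$.
\end{theorem}

Each module $\Der_\mu(h)$ is free over $S$, with a basis given by a closed recursive formula (Proposition~\ref{prop:free-basis}).
Theorem~\ref{thm:main} therefore yields a finite presentation by generators and relations (Remark~\ref{rmk:presentation}).
We also obtain a $\ZZ$-basis of the ring (Theorem~\ref{thm:basis}).

The strategy comes from the work of Angarone, Commins, Karn, Murai, and Rhoades \cite{ACKMR} on superspace coinvariants.
They realize the ideals of interest as images of free derivation modules, and they enlarge their arrangements to a class of
{\em southwest arrangements}. This class is closed under deleting, and restricting to, the last coordinate hyperplane $x_b = 0$.
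The resulting short exact sequences, whose first map is multiplication by $x_b$, produce monomial bases.
Their algebraic argument relies on Poincar\'e duality, which our rings usually lack.
We recover the exact sequences from geometry, by viewing coordinate hyperplanes as conditions on vectors
which generate $\CC^n$ under a matrix (Lemma~\ref{lem:sw-recursion}).
The locus where the vectors fail to generate then accounts for exactly the ideal $\ccc_{\blam,h}$ (Proposition~\ref{prop:kernel}).

Several other ingredients have earlier sources.
The fillings and monomials of Section~\ref{Southwest} extend those of Tymoczko \cite{TymPaving} and Mbirika \cite{Mbirika}.
The affine spaces of matrices in Section~\ref{Cohomology} are normal forms from linear control theory \cite{Popov}, and are close to the
slices of Mirkovi\'c--Vybornov \cite{MV}.
Computing a Chow ring by removing a closed locus from a quotient stack is a standard technique; see \cite{Franzen} for
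a related use of generating vectors.

Here is an outline.
{\bf Section~\ref{Background}} fixes notation and lists the facts about Chow groups that we use.
In {\bf Section~\ref{Derivation}} we give a basis of $\Der_\mu(h)$ and identify this algebra with an equivariant Chow ring.
{\bf Section~\ref{Southwest}} develops the deletion-restriction recursion.
{\bf Section~\ref{Ideal}} interprets $\ccc_{\blam,h}$ geometrically, and
{\bf Section~\ref{Cohomology}} proves Theorem~\ref{thm:main}.
We close with questions in {\bf Section~\ref{Conclusion}}. One computation is postponed to an appendix.

\section{Background}
\label{Background}

\subsection{Matrices and colorings}
Let $V = \CC^n$ have standard basis $\ee_1, \dots, \ee_n$.
Let $T \subseteq B \subseteq GL_n$ be the diagonal and upper triangular subgroups.
For $K \subseteq [n]$, write $V_K$ for the span of $\{\ee_i : i \in K\}$ and $T_K$ for the diagonal torus of $GL(V_K)$. Set
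\begin{equation}
H_K := \{ Y \in \End(V_K) \,:\, Y_{ij} = 0 \text{ whenever } i > h(j) \}, \qquad H := H_{[n]}.
\end{equation}
The space $H_K$ contains the scalars and is stable under conjugation by upper triangular matrices.

For $\kappa \in \Col(\mu)$, put $J_c(\kappa) := \kappa^{-1}([c])$. We order $\Col(\mu)$ totally by declaring $\kappa' < \kappa$ if
\begin{equation}
\sum_{a \, \in \, J_c(\kappa')} 2^a < \sum_{a \, \in \, J_c(\kappa)} 2^a
\quad \text{for the largest $c$ with $J_c(\kappa') \neq J_c(\kappa)$.}
\end{equation}
If $a < b$ and $\kappa(a) < \kappa(b)$, then $\kappa < \kappa \circ (a\,b)$. We will need the products
\begin{equation}
\beta_\kappa := \prod_{\substack{a \, < \, b \, \leq \, h(a) \\ \kappa(a) \, < \, \kappa(b)}} (x_b - x_a).
\end{equation}

Let $P^\kappa$ be the partial flag with $P^\kappa_c = V_{J_c(\kappa)}$. The $B$-orbits of the $P^\kappa$ are the Schubert cells of a partial flag variety.
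Our order refines the Bruhat order, so the union of the cells indexed by $\kappa' \leq \kappa$ is closed.
Let $B_\kappa \subseteq B$ be the group of unipotent matrices whose $(i,j)$-entry, for $i < j$, vanishes unless $\kappa(i) > \kappa(j)$.
It acts simply transitively on the cell of $P^\kappa$. As a variety with the conjugation action of $T$, it is a representation.

\subsection{Equivariant Chow groups}
Varieties are complex and may be reducible. Chow groups and cohomology have coefficients in $\ZZ$.
We write $A^T_*(M)$ for the equivariant Chow group \cite{EG} of a $T$-variety $M$, and $A_T^*(M)$ for the Chow ring when $M$ is smooth.
We identify $A_T^*(\mathrm{pt}) = S$, where $x_i$ is the weight of $\ee_i$.
The following facts hold for any torus. They follow from \cite[Chs.\ 1, 3, 6, 14]{Fulton}, applied to the
finite-dimensional Borel constructions of \cite{EG}. All maps and bundles are equivariant.
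\begin{enumerate}[label=(C\arabic*)]
\item \label{C:loc} For $Z \subseteq M$ closed and invariant, the sequence $A^T_*(Z) \to A^T_*(M) \to A^T_*(M - Z) \to 0$ is exact.
\item \label{C:bundle} Pullback to the total space of a vector bundle is an isomorphism.
If $\PP$ is a projective space with trivial action and hyperplane class $\xi$, then $A^T_*(M \times \PP)$ is generated by the classes
$\alpha \times \xi^i$ with $\alpha \in A^T_*(M)$ and $0 \leq i \leq \dim \PP$.
\item \label{C:bij} Pushforward along a proper bijective morphism is surjective. (In characteristic zero, such a morphism maps each subvariety birationally onto its image.)
\item \label{C:ind} If $T' \subseteq T$ is a subtorus and $M$ is a smooth $T'$-variety, then $A_T^*(T \times^{T'} M) = A_{T'}^*(M)$. The same holds in cohomology.
\item \label{C:gysin} A section $\sigma$ of a vector bundle on $M$ with zero scheme $Z$ gives a map $\sigma^!: A^T_*(M) \to A^T_*(Z)$
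which commutes with restriction to open sets. Its composition with pushforward to $M$ is the cap product with the top Chern class.
If $M \to M_0$ is a vector bundle and $\sigma$ comes from a surjection of vector bundles on $M_0$, then $\sigma^!$
sends the pullback of $\alpha \in A^T_*(M_0)$ to the pullback of $\alpha$ to the kernel bundle $Z$.
\item \label{C:etale} If $\rho$ is a finite \'etale map of smooth varieties and $y$ is a fixed point of the target,
then $(\rho_* \alpha)|_y = \sum_{\rho(y') = y} \alpha|_{y'}$.
\end{enumerate}
By \ref{C:loc} and \ref{C:bundle}, the Chow ring of an invariant open subset of a representation of $T$ is a quotient of $S$.

For smooth $M$ there is a cycle map $A_T^*(M) \to H_T^{2*}(M)$, which is a ring homomorphism.
If $Z$ is a closed invariant submanifold of codimension $r$ in a complex $T$-manifold $M$, and both $Z$ and $M - Z$ have
equivariant cohomology only in even degrees, then so does $M$. In that case the Gysin sequence reads
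\begin{equation}
\label{eq:gysin}
0 \longrightarrow H_T^{* - 2r}(Z) \longrightarrow H_T^*(M) \longrightarrow H_T^*(M - Z) \longrightarrow 0.
\end{equation}
The first map sends the restriction of a class $\alpha \in H_T^*(M)$ to $[Z] \cdot \alpha$.

\section{Derivation modules of colorings}
\label{Derivation}

\subsection{Free bases}
A {\em flow-up family} is a collection of homogeneous elements $\varphi_\kappa \in \Der_\mu(h)$, one for each $\kappa \in \Col(\mu)$, such that
$\varphi_\kappa(\kappa) = \beta_\kappa$ and $\varphi_\kappa(\kappa') = 0$ for $\kappa' > \kappa$.
The next lemma stands in for Saito's Criterion.

\begin{lemma}
\label{lem:flow-up}
Any flow-up family is an $S$-basis of $\Der_\mu(h)$. An element which vanishes at all $\kappa' > \kappa$ is an $S$-linear combination of the
$\varphi_{\kappa'}$ with $\kappa' \leq \kappa$.
\end{lemma}

\begin{proof}
Linear independence follows from triangularity.
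Let $\varphi \in \Der_\mu(h)$ vanish at all colorings greater than $\kappa$.
For each factor $x_b - x_a$ of $\beta_\kappa$ we have $\kappa \circ (a\,b) > \kappa$, so this factor divides $\varphi(\kappa)$.
The factors are pairwise nonassociate primes of $S$, so $\beta_\kappa \mid \varphi(\kappa)$.
Subtract $(\varphi(\kappa)/\beta_\kappa) \cdot \varphi_\kappa$ and induct.
\end{proof}

We build a flow-up family one color at a time.
Let $\ell \geq 2$, let $\mu^- := (\mu_1, \dots, \mu_{\ell-1})$, and let $J = \{j_1 < \cdots < j_m\} \subseteq [n]$ have size $m = n - \mu_\ell$.
The formula $h_J(r) := \max\{s : j_s \leq h(j_r)\}$ defines a Hessenberg function on $[m]$.
A sequence $\ba = (a_1, \dots, a_m)$ of distinct elements of $[n]$ is {\em admissible} if $a_r \leq j_r$ for all $r$. Put
\begin{equation}
\label{eq:weight}
w_J(z_1, \dots, z_m) := \frac{\prod_{r=1}^m \prod_{j_r < i \leq h(j_r)} (x_i - z_r)}{\prod_{r < s \leq h_J(r)} (z_s - z_r)}
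\end{equation}
and write $x_\ba := (x_{a_1}, \dots, x_{a_m})$.
We regard the values of $\psi \in \Der_{\mu^-}(h_J)$ as polynomials in $z_1, \dots, z_m$. For $\kappa \in \Col(\mu)$, define
\begin{equation}
\label{eq:Psi}
\Psi_J(\psi)(\kappa) := \sum_{\ba} \psi(\kappa \circ \ba)(x_\ba) \cdot w_J(x_\ba).
\end{equation}
The sum is over the admissible orderings $\ba$ of $J_{\ell-1}(\kappa)$, and $\kappa \circ \ba$ is the coloring $r \mapsto \kappa(a_r)$ of $[m]$.
This formula is modeled on torus localization for the resolutions of Kempf and Laksov \cite{KL}.

\begin{lemma}
\label{lem:Psi}
We have $\Psi_J(\psi) \in \Der_\mu(h)$ for every $\psi \in \Der_{\mu^-}(h_J)$.
\end{lemma}

The proof is a direct computation, which we give in Section~\ref{Appendix}.

\begin{proposition}
\label{prop:free-basis}
Define $\varphi_\kappa := 1$ if $\ell = 1$. If $\ell \geq 2$, let $J := J_{\ell-1}(\kappa)$, let $\kappa^-$ be the coloring $r \mapsto \kappa(j_r)$, and define
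$\varphi_\kappa := \Psi_J(\varphi_{\kappa^-})$. The $\varphi_\kappa$ form a flow-up family, and hence an $S$-basis of $\Der_\mu(h)$.
\end{proposition}

\begin{proof}
Homogeneity is clear. Let $\kappa' \geq \kappa$.
If $J_{\ell-1}(\kappa') \neq J$, then $\sum_{a \in J_{\ell-1}(\kappa')} 2^a > \sum_{j \in J} 2^j$.
Thus $J_{\ell-1}(\kappa')$ has no admissible ordering, and $\varphi_\kappa(\kappa') = 0$.
If $J_{\ell-1}(\kappa') = J$, the increasing ordering is the only admissible one, and
\begin{equation*}
\varphi_\kappa(\kappa') = \varphi_{\kappa^-}(\kappa'^-)(x_{j_1}, \dots, x_{j_m}) \cdot
\prod_{\substack{j \, \in \, J, \ i \, \notin \, J \\ j \, < \, i \, \leq \, h(j)}} (x_i - x_j).
\end{equation*}
By induction on $\ell$, this is $0$ for $\kappa' > \kappa$ and $\beta_\kappa$ for $\kappa' = \kappa$.
\end{proof}

For $\mu = (1,n-1)$ we get the derivations $\sum_{a \leq j} \prod_{j < i \leq h(j)} (x_i - x_a) \, \partial_a$.
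Up to signs and the order of the variables, this is the basis for the derivation module of $\AAA_h$ used in \cite{AHMMS, ACKMR}.

\subsection{A geometric model}
Let $P = (0 = P_0 \subseteq P_1 \subseteq \cdots \subseteq P_\ell = V)$ be a partial flag whose quotients $Q_c := P_c/P_{c-1}$ have dimensions $\mu_c$.
A matrix $Y$ which preserves $P$ induces operators $Y_c$ on the $Q_c$. Define the $B$-variety
\begin{equation}
\WWW_\mu := \{ (Y,P) \,:\, \text{$Y \in H$ preserves $P$, and no two of $Y_1, \dots, Y_\ell$ share an eigenvalue} \}.
\end{equation}
The projection $\WWW_\mu \to H$ is \'etale.
To see this, note that the pairs $(Y,P)$ with $Y \in \End(V)$ preserving $P$ form a smooth variety of dimension $n^2$.
Its projection to $\End(V)$ is \'etale wherever $\mathrm{ad}(Y)$ is invertible on $\End(V)$ modulo the stabilizer of $P$.
The eigenvalues of $\mathrm{ad}(Y)$ there are differences of eigenvalues of $Y_c$ and $Y_{c'}$ with $c \neq c'$. Now change base to $H$.
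In particular, $\WWW_\mu$ is smooth of pure dimension $\dim H$.

Let $\WWW_\kappa \subseteq \WWW_\mu$ be the locus where $P$ lies in the Schubert cell of $P^\kappa$.
The unions $\WWW_{\leq \kappa} := \bigcup_{\kappa' \leq \kappa} \WWW_{\kappa'}$ are closed.
Let $N_\kappa \subseteq H$ be spanned by the matrix units in $H$ at positions $(i,j)$ with $\kappa(i) < \kappa(j)$.
Moving $P$ to $P^\kappa$ by the unique element of $B_\kappa$ gives a $T$-equivariant isomorphism
\begin{equation}
\label{eq:stratum}
\WWW_\kappa \cong B_\kappa \times N_\kappa \times \Big( \prod_{c \, = \, 1}^\ell H_{K_c(\kappa)} \Big)^{\circ},
\end{equation}
where $\circ$ denotes the open subset on which no two factors share an eigenvalue.

Fix a diagonal matrix $Y^0$ with distinct entries. The points $y_\kappa := (Y^0,P^\kappa)$ are fixed by $T$.
For $\alpha \in A_T^*(\WWW_\mu)$, let $\res(\alpha): \Col(\mu) \to S$ be the function $\kappa \mapsto \alpha|_{y_\kappa}$.

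\begin{proposition}
\label{prop:chow-spline}
The map $\res$ is an isomorphism of graded $S$-algebras $A_T^*(\WWW_\mu) \to \Der_\mu(h)$.
It sends the classes $\gamma_\kappa := [\overline{\WWW_\kappa}]$ to a flow-up family.
\end{proposition}

\begin{proof}
Let $a \sim b$, and let $T' \subseteq T$ be the kernel of the character $x_a - x_b$, so that $A_{T'}^*(\mathrm{pt}) = S/(x_a - x_b)$.
As $g$ ranges over the copy of $GL_2$ acting on $\ee_a$ and $\ee_b$, the points $(g Y^0 g^{-1}, g P^\kappa)$ lie in $\WWW_\mu$ and are fixed by $T'$.
This family joins $y_\kappa$ to a point $(Y^1, P^{\kappa \circ (a\,b)})$ with $Y^1$ diagonal.
The diagonal matrices with distinct entries give a second family of fixed points, joining this point to $y_{\kappa \circ (a\,b)}$.
On a smooth irreducible variety with trivial $T'$-action, an equivariant class has the same restriction to every point.
Therefore $\res(\alpha) \in \Der_\mu(h)$.

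If $\kappa' > \kappa$, then $y_{\kappa'} \notin \WWW_{\leq \kappa}$, so $\gamma_\kappa$ restricts to zero at $y_{\kappa'}$.
Its restriction at $y_\kappa$ is the product of the weights of the normal space to $\WWW_\kappa$.
The tangent space of $\WWW_\mu$ at $y_\kappa$ is $H$, with weights $x_i - x_j$ for $i \leq h(j)$.
By \eqref{eq:stratum}, the tangent space of $\WWW_\kappa$ accounts for the pairs $(i,j)$ with $\kappa(i) \leq \kappa(j)$ and for those with $i < j$.
The remaining weights multiply to $\beta_\kappa$. Thus the $\res(\gamma_\kappa)$ form a flow-up family.

Each $\WWW_\kappa$ is an open subset of a representation, so \ref{C:loc} shows that the $\gamma_\kappa$ generate $A_T^*(\WWW_\mu)$ over $S$.
By Lemma~\ref{lem:flow-up}, $\res$ sends this generating set to a basis. It is therefore an isomorphism.
\end{proof}

\subsection{Transfers}
Given $c \in [\ell]$ and $0 \leq m \leq \mu_c$, let $\ZZZ_{c,m}$ be the variety of triples $(Y,P,E)$ where $(Y,P) \in \WWW_\mu$ and
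$E \subseteq Q_c$ is a $Y_c$-stable subspace of dimension $m$. It may be singular.
The projection $\rho: \ZZZ_{c,m} \to \WWW_\mu$ is proper.

\begin{lemma}
\label{lem:transfer}
The image of the transfer $\ccc_{c,m,d}$ consists of the elements
\begin{equation*}
\res\big( \rho_*( c_d(Q_c/E) \cap \alpha ) \big), \qquad \alpha \in A^T_*(\ZZZ_{c,m}).
\end{equation*}
\end{lemma}

\begin{proof}
The open subset of $\ZZZ_{c,m}$ where $Y_c$ has no common eigenvalue on $E$ and $Q_c/E$ is $\WWW_{\mu[c,m]}$.
Restrict $\alpha$ to this open set and apply $\res$ to obtain $\psi \in \Der_{\mu[c,m]}(h)$.
Every $\psi$ arises in this way, by \ref{C:loc} and Proposition~\ref{prop:chow-spline}.
Over the open set where $Y$ has $n$ distinct eigenvalues, $\ZZZ_{c,m}$ agrees with $\WWW_{\mu[c,m]}$ and $\rho$ is finite \'etale.
The fiber over $y_\kappa$ consists of the points $y_{(\kappa,A)}$, and $c_d(Q_c/E)$ restricts to $e_d(K_c(\kappa) - A)$ at such a point.
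By \ref{C:etale}, the displayed element equals $\ccc_{c,m,d}(\psi)$.
\end{proof}

\section{Southwest data}
\label{Southwest}

\subsection{Southwest combinatorics}
The following objects take the place of southwest arrangements.

\begin{defn}
\label{def:datum}
A {\em southwest datum} is a triple $D = (K,\alpha,p)$ consisting of a subset $K \subseteq [n]$, a sequence $\alpha = (\alpha_1, \dots, \alpha_k)$ of
nonnegative integers with sum $|K|$, and a sequence $p = (p_1, \dots, p_k)$ in $\{0, 1, \dots, n\}$.
\end{defn}

Suppose $K \neq \varnothing$, and let $r$ be the first index for which $\alpha_r$ is maximal.
We call $D$ {\em void} if $K \cap [p_r] = \varnothing$. Otherwise the {\em pivot} of $D$ is $b := \max (K \cap [p_r])$, and we define two new data.
\begin{itemize}
\item The {\em deletion} $D \setminus b$ is obtained by replacing $p_r$ with $b - 1$.
\item The {\em restriction} $D^b$ is obtained by replacing $K$, $\alpha_r$, $p_r$ with $K - \{b\}$, $\alpha_r - 1$, $h(b)$.
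\end{itemize}
When $k = 1$, the datum $D$ encodes the arrangement in $V_K$ with hyperplanes $x_i = x_j$ for $i \sim j$ and $x_j = 0$ for $j \leq p_1$.
This is a southwest arrangement in the sense of \cite{ACKMR}, and our two operations are the deletion of, and restriction to, the hyperplane $x_b = 0$ used there.

The {\em diagram} of $D$ has $\alpha_s$ left-justified boxes in row $s$.
We read its columns from right to left, and each column from top to bottom. Write $u \prec u'$ if the box $u$ is read before $u'$.
Given a bijection $\pi$ from the boxes to $K$, put
\begin{equation}
\bound(u) := \begin{cases}
p_s & \text{if $u$ is the last box in row $s$,} \\
h(\pi(u^+)) & \text{if $u^+$ is the box immediately to the right of $u$.}
\end{cases}
\end{equation}
We call $\pi$ a {\em filling} of $D$ if $\pi(u) \leq \bound(u)$ for all $u$. Its monomial is
\begin{equation}
x^\pi := \prod_{\substack{u \, \prec \, u' \\ \pi(u) \, < \, \pi(u') \, \leq \, \bound(u)}} x_{\pi(u')}.
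\end{equation}
Let $\MMM(D)$ be the multiset of the monomials $x^\pi$ of all fillings of $D$.
If $K = \varnothing$ then $\MMM(D) = \{1\}$, and if $D$ is void then $\MMM(D) = \varnothing$.

For example, let $h = (2,3,4,4)$, $K = [4]$, $\alpha = (2,2)$, and $p = (4,4)$. The filling
\begin{center}
\begin{ytableau} 3 & 2 \\ 1 & 4 \end{ytableau}
\end{center}
is read in the order $2,4,3,1$, the caps are $4,4,3,4$, and the monomial is $x_3 x_4$.

\begin{lemma}
\label{lem:filling-recursion}
If $D$ has pivot $b$, then $\MMM(D) = x_b \cdot \MMM(D \setminus b) \sqcup \MMM(D^b)$.
\end{lemma}

\begin{proof}
The first box $u$ in reading order is the last box of row $r$, and any filling has $\pi(u) \leq b$.
The fillings with $\pi(u) < b$ are exactly the fillings of $D \setminus b$.
Lowering $\bound(u)$ to $b-1$ removes one factor from $x^\pi$, namely $x_b$.
If $\pi(u) = b$, then $u$ contributes no factor. Erasing $u$ leaves the other caps unchanged
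and gives a bijection onto the fillings of $D^b$.
\end{proof}

\subsection{Southwest geometry}
For a datum $D = (K,\alpha,p)$, define
\begin{equation}
U(D) := \Big\{ (Y,v_1,\dots,v_k) \in H_K \times \prod_{s \, = \, 1}^k V_{K \cap [p_s]} \,:\,
\begin{array}{c} \text{the vectors $Y^i v_s$ with $0 \leq i < \alpha_s$} \\ \text{form a basis of $V_K$} \end{array} \Big\}.
\end{equation}
This is an open subset of a representation of the upper triangular group in $GL(V_K)$.
It is a point if $K = \varnothing$, and it is empty if $D$ is void.

\begin{lemma}
\label{lem:sw-recursion}
Let $D$ have pivot $b$, and put $K' := K - \{b\}$.
\begin{enumerate}
\item The variety $U(D \setminus b)$ is a smooth closed hypersurface in $U(D)$, possibly empty, with equivariant class $x_b$.
\item Its complement is isomorphic to $T_K \times^{T_{K'}} (U(D^b) \times R)$ for a representation $R$ of $T_{K'}$.
\end{enumerate}
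\end{lemma}

\begin{proof}
The subvariety $U(D \setminus b)$ is cut out by the $b^{th}$ coordinate of $v_r$, which proves (1).

For (2), rescaling $\ee_b$ identifies the complement with $T_K \times^{T_{K'}} M$, where $M \subseteq U(D)$ is the locus on which this coordinate is $1$.
Let $G$ be the group of unipotent upper triangular matrices which agree with the identity outside column $b$.
As a $T_{K'}$-variety it is a representation.
It acts simply transitively on the vectors in $V_{K \cap [b]}$ with $b^{th}$ coordinate $1$.
Hence $M \cong G \times M'$, where $M' \subseteq U(D)$ is the locus $v_r = \ee_b$.

Let $\mathrm{pr}: V_K \to V_{K'}$ be the projection which kills $\ee_b$.
Given $(Y,v)$ with $v_r = \ee_b$, let $Y' \in H_{K'}$ be obtained from $Y$ by erasing row and column $b$, and set
\begin{equation*}
v'_r := \mathrm{pr}(Y \ee_b) \in V_{K' \cap [h(b)]}, \qquad v'_s := \mathrm{pr}(v_s) \quad (s \neq r).
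\end{equation*}
The pair $(Y,v)$ amounts to the pair $(Y',v')$ together with row $b$ of $Y$ and the $b^{th}$ coordinates of the $v_s$ for $s \neq r$.
These last coordinates range over a representation of $T_{K'}$.
It remains to show that $(Y,v) \in U(D)$ if and only if $(Y',v') \in U(D^b)$.

For any $u \in V_K$ with $b^{th}$ coordinate $u_b$ we have $\mathrm{pr}(Yu) = Y' \mathrm{pr}(u) + u_b v'_r$.
Let $C_i$ be the span of $v'_r, Y' v'_r, \dots, Y'^{\,i-1} v'_r$. Induction on $i$ gives
\begin{equation*}
\mathrm{pr}(Y^{i+1} v_r) \in Y'^{\,i} v'_r + C_i, \qquad \mathrm{pr}(Y^i v_s) \in Y'^{\,i} v'_s + C_i \quad (s \neq r).
\end{equation*}
The projections of $Y v_r, \dots, Y^{\alpha_r - 1} v_r$ therefore span $C_{\alpha_r - 1}$.
Because $\alpha_r$ is maximal, we have $C_i \subseteq C_{\alpha_r - 1}$ whenever $i < \alpha_s$.
So the projections of the vectors in the definition of $U(D)$ have the same span as the vectors in the definition of $U(D^b)$.
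Since $v_r$ spans the kernel of $\mathrm{pr}$, the first family spans $V_K$ exactly when the second spans $V_{K'}$.
\end{proof}

\subsection{Monomial bases}
Let $\bD = (D_1, \dots, D_\ell)$ be a list of data whose underlying sets are pairwise disjoint, with union $K$.
Put $U(\bD) := \prod_c U(D_c)$, and let $\MMM(\bD)$ be the multiset of products of one monomial from each $\MMM(D_c)$.

\begin{theorem}
\label{thm:sw-basis}
The family $\MMM(\bD)$ spans $A^*_{T_K}(U(\bD))$ over $\ZZ$ and is a $\ZZ$-basis of $H^*_{T_K}(U(\bD))$.
\end{theorem}

\begin{proof}
We induct first on $|K|$ and then on the sum of all entries of the sequences $p$.
The claim holds if $K = \varnothing$ or if some $D_c$ is void.
Otherwise some $D_c$ has a pivot $b$. Let $\bD \setminus b$ and $\bD^b$ be obtained by applying deletion and restriction to this member of the list.
Lemma~\ref{lem:sw-recursion}, together with \ref{C:bundle} and \ref{C:ind}, identifies the Chow ring and cohomology of
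$U(\bD) - U(\bD \setminus b)$ with those of $U(\bD^b)$. This identification fixes $x_i$ for $i \neq b$ and sends $x_b$ to zero.
By induction and \eqref{eq:gysin}, we have a short exact sequence
\begin{equation}
\label{eq:key-exact}
0 \longrightarrow H^{*-2}_{T_K}(U(\bD \setminus b)) \xrightarrow{\ \times x_b \ } H^*_{T_K}(U(\bD))
\longrightarrow H^*_{T_{K - \{b\}}}(U(\bD^b)) \longrightarrow 0.
\end{equation}
By \ref{C:loc}, the corresponding sequence of Chow groups is right exact.
Both claims now follow from Lemma~\ref{lem:filling-recursion} and induction.
\end{proof}

\section{The Solomon--Terao ideal}
\label{Ideal}

Fix $\blam$, and let $k_c$ be the number of parts of $\lambda^{(c)}$.
Let $\widetilde{\WWW}$ be the total space of the vector bundle $\bigoplus_c Q_c^{\oplus k_c}$ on $\WWW_\mu$.
Its points are triples $(Y,P,v)$, where $v$ is a list of vectors $v_{c,r} \in Q_c$ for $1 \leq r \leq k_c$.
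Let $\DDD_c \subseteq \widetilde{\WWW}$ be the closed set where the vectors
\begin{equation}
Y_c^i \, v_{c,r} \qquad (1 \leq r \leq k_c, \ \ 0 \leq i < \lambda^{(c)}_r)
\end{equation}
are linearly dependent, and let $\widetilde{\UUU} := \widetilde{\WWW} - \bigcup_c \DDD_c$.
Proposition~\ref{prop:chow-spline}, \ref{C:loc}, and \ref{C:bundle} give a surjection
\begin{equation}
\label{eq:surjection}
\Der_\mu(h) \cong A_T^*(\widetilde{\WWW}) \twoheadrightarrow A_T^*(\widetilde{\UUU}).
\end{equation}
Its kernel is the sum of the images of the groups $A^T_*(\DDD_c)$.

\begin{proposition}
\label{prop:kernel}
The kernel of \eqref{eq:surjection} is $\ccc_{\blam,h}$, so that $A_T^*(\widetilde{\UUU}) \cong \ST(\blam,h)$.
\end{proposition}

We treat one color at a time. For the rest of this section, fix $c$ and abbreviate
$\lambda := \lambda^{(c)}$, $k := k_c$, $Q := Q_c$, and $v_r := v_{c,r}$.

For $f = (f_1, \dots, f_k) \in \CC[z]^k$, put $f \cdot v := \sum_r f_r(Y_c) v_r \in Q$. A {\em relation} at a point of $\widetilde{\WWW}$ is a nonzero $f$ with $f \cdot v = 0$.
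Let $\epsilon_1, \dots, \epsilon_k$ be the standard basis of $\CC[z]^k$.
We order the monomials $z^i \epsilon_r$ lexicographically by the pair $(i - \lambda_r, r)$, and write $\lead(f)$ for the largest monomial of $f$.
We have $\lead(gf) = z^{\deg g} \, \lead(f)$ for nonzero $g \in \CC[z]$.
Call $z^i \epsilon_r$ {\em small} if $i < \lambda_r$. The small monomials form an initial segment of the order.
A point lies in $\DDD_c$ if and only if it has a relation whose leading monomial is small.

A {\em type} is a pair $\tau = (\eta,m)$, where $\eta$ is a monomial, $m \geq 0$, and $z^m \eta$ is small.
We order the finite set of types by
\begin{equation}
(\eta',m') < (\eta,m) \quad \text{if} \quad z^{m'} \eta' < z^m \eta, \quad \text{or if} \quad z^{m'} \eta' = z^m \eta \ \text{ and } \ m' > m.
\end{equation}
At a point of $\DDD_c$, the relation with the least leading monomial is unique up to a scalar.
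Write it as $gf$, where $g$ is monic and the entries of $f$ have no common factor.
The {\em type of the point} is $(\lead(f), \deg g)$.

For a type $\tau = (\eta,m)$, let $L_\eta \subseteq \CC[z]^k$ be spanned by the monomials $\leq \eta$. Then
\begin{equation}
\label{eq:dimension}
\dim L_\eta \leq \sum_{r \, = \, 1}^k \max(\lambda_r - m, 0) = \mu_c - m - t_m(\lambda).
\end{equation}
For each $0 \leq m < \lambda_1$, equality holds for the largest $\eta$ such that $(\eta,m)$ is a type.
Let $\widetilde{\ZZZ}_{c,m}$ be the pullback of the vector bundle $\widetilde{\WWW}$ to $\ZZZ_{c,m}$, and let $T$ act trivially on $\PP(L_\eta)$.
On $\widetilde{\ZZZ}_{c,m} \times \PP(L_\eta)$, the class of $f \cdot v$ modulo $E$ defines a section $\sigma$ of $(Q/E) \otimes \OOO(1)$.
Its zero scheme is
\begin{equation}
\YYY_\tau := \{ (Y,P,v,E,[f]) \,:\, f \cdot v \in E \}.
\end{equation}
The projection $q_\tau: \YYY_\tau \to \widetilde{\WWW}$ is proper.

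\begin{lemma}
\label{lem:witness}
Let $\tau = (\eta,m)$ be a type.
\begin{enumerate}
\item Every point in the image of $q_\tau$ lies in $\DDD_c$ and has type $\leq \tau$.
\item Every point of type $\tau$ has exactly one preimage $(E,[f])$ under $q_\tau$, and the entries of $f$ have no common factor.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose a point has a preimage $(E,[f'])$. Let $g'$ be the characteristic polynomial of $Y_c$ on $E$.
Then $g'f'$ is a relation with $\lead(g'f') \leq z^m \eta$, so the point lies in $\DDD_c$.
Let $gf$ be its least relation, factored as above.
If $\lead(gf) < z^m \eta$, the type of the point is less than $\tau$.
Otherwise $g'f'$ is a scalar multiple of $gf$. Hence $g' \mid g$ and $\deg g \geq m$, so the type is at most $\tau$. This proves (1).
It also shows that $[f'] = [f]$ when the type equals $\tau$.

Now take any point of type $\tau$, and put $u := f \cdot v$. We have $g(Y_c) u = 0$.
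If a nonzero polynomial $g_1$ of degree less than $m$ killed $u$, then $g_1 f$ would be a relation with a smaller leading monomial than $gf$.
So $\CC[Y_c] u$ has dimension exactly $m$. It is therefore the unique stable subspace of dimension $m$ containing $u$, and (2) follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:kernel}]
For a type $\tau = (\eta,m)$, let
\begin{equation*}
\zeta_\tau: A^T_*(\ZZZ_{c,m} \times \PP(L_\eta)) \longrightarrow A^T_*(\YYY_\tau)
\end{equation*}
be the pullback to $\widetilde{\ZZZ}_{c,m} \times \PP(L_\eta)$ followed by $\sigma^!$.
We first show that the images of the maps $q_{\tau *} \zeta_\tau$ generate $A^T_*(\DDD_c)$.

By Lemma~\ref{lem:witness}, the set $\DDD_{\leq \tau}$ of points of type $\leq \tau$ is the union of the images of the $q_{\tau'}$ for $\tau' \leq \tau$.
So it is closed, and the set $\DDD_\tau$ of points of type $\tau$ is open in it.
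The open subset $\YYY_\tau^\circ := q_\tau^{-1}(\DDD_\tau)$ of $\YYY_\tau$ maps properly and bijectively onto $\DDD_\tau$.

Let $O \subseteq \ZZZ_{c,m} \times \PP(L_\eta)$ be the open set over which the linear map $Q^{\oplus k} \to (Q/E) \otimes \OOO(1)$ defining $\sigma$ is surjective.
The part of $\YYY_\tau$ above $O$ is a vector bundle on $O$.
It contains $\Y_\tau^\circ$: if the entries of $f$ have no common factor, they generate the unit ideal of $\CC[z]$, so $v \mapsto f \cdot v$ maps onto $Q$.
By \ref{C:loc}, \ref{C:bundle}, and \ref{C:gysin}, the map $\zeta_\tau$ followed by restriction to $\YYY_\tau^\circ$ is surjective.
By \ref{C:bij}, the map $q_{\tau *} \zeta_\tau$ followed by restriction to $\DDD_\tau$ is surjective as well.
Induction on $\tau$ using \ref{C:loc} proves the claim.

Next we push forward to $\widetilde{\WWW}$. The top Chern class of $(Q/E) \otimes \OOO(1)$ is $\sum_d c_d(Q/E) \, \xi^{\mu_c - m - d}$.
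For $\alpha \in A^T_*(\ZZZ_{c,m})$ and $0 \leq i < \dim L_\eta$, it follows from \ref{C:gysin} that $q_{\tau *} \zeta_\tau(\alpha \times \xi^i)$ is the pullback to
$\widetilde{\WWW}$ of
\begin{equation*}
\rho_*( c_d(Q/E) \cap \alpha ), \qquad \text{where } d = \mu_c - m - \dim L_\eta + 1 + i.
\end{equation*}
By \eqref{eq:dimension} and the sentence after it, the pairs $(m,d)$ which occur are exactly those with
$0 \leq m < \lambda_1$ and $t_m(\lambda) < d \leq \mu_c - m$.
Every other transfer $\ccc_{c,m,d}$ with $d > t_m(\lambda)$ is zero.
Indeed, $\ccc_{c,m,d} = 0$ for $d > \mu_c - m$, and $t_m(\lambda) = \mu_c - m$ for $m \geq \lambda_1$.
By Lemma~\ref{lem:transfer}, the image of $A^T_*(\DDD_c)$ in $\Der_\mu(h)$ is the sum of the images of the $\ccc_{c,m,d}$ with $d > t_m(\lambda)$.
Summing over $c$ completes the proof.
\end{proof}

\section{Cohomology of Hessenberg varieties}
\label{Cohomology}

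\subsection{A family containing $\Hess(X,h)$}
Let $X$ have Jordan type $\blam$ and eigenvalues $\omega_1, \dots, \omega_\ell$.
Choose a Jordan basis $\{ \mathbf{f}_{c,r,i} : 0 \leq i < \lambda^{(c)}_r \}$ of $V$ with $\mathbf{f}_{c,r,i} = (X - \omega_c)^i \mathbf{f}_{c,r,0}$.
Let $\SSS$ be the affine space of operators $Z = \bigoplus_c Z_c$ which preserve each generalized eigenspace of $X$ and satisfy
\begin{equation}
(Z - \omega_c) \mathbf{f}_{c,r,i} = \mathbf{f}_{c,r,i+1} \qquad \text{for } i + 1 < \lambda^{(c)}_r.
\end{equation}
Coordinates on $\SSS$ are given by the expansions
\begin{equation}
\label{eq:coordinates}
(Z - \omega_c)^{\lambda^{(c)}_r} \, \mathbf{f}_{c,r,0} = \sum_{s,j} z_{c,r,s,j} \, \mathbf{f}_{c,s,j},
\end{equation}
and $X$ is the origin. Put $\|Z_c\| := \max_{r,s,j} |z_{c,r,s,j}|^{1/(\lambda^{(c)}_s - j)}$.
Let $\SSS^\circ \subseteq \SSS$ be the open set where no two of the $Z_c$ share an eigenvalue, and define
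\begin{equation}
\UUU := \{ (Z,F_\bullet) \in \SSS^\circ \times \Fl_n \,:\, Z F_j \subseteq F_{h(j)} \text{ for all } j \}.
\end{equation}
The projection $\UUU \to \SSS^\circ$ is proper, and its fiber over $X$ is $\Hess(X,h)$.

Let $(Y,P,v) \in \widetilde{\UUU}$. Since the $Y_c$ have disjoint spectra, $P$ has a unique $Y$-stable splitting $V = \bigoplus_c Q_c$.
This splitting depends continuously on $(Y,P)$, and we use it to regard each $v_{c,r}$ as a vector in $V$.
There is a unique $g \in GL_n$ with $g \mathbf{f}_{c,r,i} = (Y - \omega_c)^i v_{c,r}$ for all $c,r,i$.
The map $(Y,P,v) \mapsto (g^{-1} Y g, g)$ identifies $\widetilde{\UUU}$ with
\begin{equation*}
\{ (Z,g) \in \SSS^\circ \times GL_n \,:\, g Z g^{-1} \in H \},
\end{equation*}
on which $B$ acts by multiplying $g$ on the left.
Setting $F_j := g^{-1} V_{[j]}$ makes $\widetilde{\UUU}$ a principal $B$-bundle over $\UUU$.
Since $B/T$ is contractible, we have $H_T^*(\widetilde{\UUU}) = H^*(\UUU)$, and $x_i$ corresponds to $c_1(F_i/F_{i-1})$.
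Together with Proposition~\ref{prop:kernel}, this gives a ring homomorphism
\begin{equation}
\Phi: \ST(\blam,h) \cong A_T^*(\widetilde{\UUU}) \longrightarrow H_T^*(\widetilde{\UUU}) = H^*(\UUU) \longrightarrow H^*(\Hess(X,h)).
\end{equation}

\subsection{The main theorem}
For $\kappa \in \Col(\mu)$, let $\bD(\kappa)$ be the list of the southwest data
\begin{equation}
D_c(\kappa) := (K_c(\kappa), \lambda^{(c)}, (n, \dots, n)) \qquad (1 \leq c \leq \ell).
\end{equation}
The next result contains Theorem~\ref{thm:main}.

\begin{theorem}
\label{thm:basis}
The map $\Phi$ is an isomorphism. For any flow-up family $\{\varphi_\kappa\}$, such as the one in Proposition~\ref{prop:free-basis}, the set
\begin{equation*}
\bigsqcup_{\kappa \, \in \, \Col(\mu)} \MMM(\bD(\kappa)) \cdot \varphi_\kappa
\end{equation*}
descends to a $\ZZ$-basis of $\ST(\blam,h) \cong H^*(\Hess(X,h);\ZZ)$.
\end{theorem}

\begin{proof}
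Let $\mathcal{B} := \bigsqcup_\kappa \MMM(\bD(\kappa)) \cdot \gamma_\kappa$, with $\gamma_\kappa$ as in Proposition~\ref{prop:chow-spline}.
Let $\widetilde{\UUU}_\kappa \subseteq \widetilde{\UUU}$ be the preimage of $\WWW_\kappa$.
As in \eqref{eq:stratum}, there is a $T$-equivariant isomorphism
\begin{equation}
\label{eq:U-stratum}
\widetilde{\UUU}_\kappa \cong B_\kappa \times N_\kappa \times U(\bD(\kappa))^\circ,
\end{equation}
where $\circ$ again means that no two of the matrices share an eigenvalue.

\medskip
{\bf Step 1:} {\em The family $\mathcal{B}$ spans $A_T^*(\widetilde{\UUU})$ over $\ZZ$.}

By \eqref{eq:U-stratum}, Theorem~\ref{thm:sw-basis}, \ref{C:loc}, and \ref{C:bundle}, the monomials $\MMM(\bD(\kappa))$ span $A_T^*(\widetilde{\UUU}_\kappa)$.
Let $M_\kappa \subseteq A_T^*(\widetilde{\UUU})$ be the $S$-submodule of classes pushed forward from the closed set
$\bigcup_{\kappa' \leq \kappa} \widetilde{\UUU}_{\kappa'}$.
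The class $\gamma_\kappa$ is pushed forward from a class on this set whose restriction to $\widetilde{\UUU}_\kappa$ is the fundamental class.
By \ref{C:loc} and induction, $M_\kappa$ is spanned over $\ZZ$ by the members of $\mathcal{B}$ indexed by $\kappa' \leq \kappa$.

\medskip
{\bf Step 2:} {\em The map $\Phi$ sends $\mathcal{B}$ to a $\ZZ$-basis of $H^*(\Hess(X,h))$.}

Let $\delta > 0$ be so small that the open set $\{ Z \in \SSS : \|Z_c\| < \delta \text{ for all } c \}$ lies in $\SSS^\circ$.
Let $\UUU^\delta$, $\widetilde{\UUU}^\delta$, and $\widetilde{\UUU}^\delta_\kappa$ be its preimages in $\UUU$, $\widetilde{\UUU}$, and $\widetilde{\UUU}_\kappa$.

For a point $y = (Y_c, v_{c,1}, \dots, v_{c,k_c})$ of $U(D_c(\kappa))$, let $Z_c$ be the matrix of $Y_c$ in the basis $(Y_c - \omega_c)^i v_{c,r}$, and put $\|y\| := \|Z_c\|$.
This function is continuous and $T$-invariant, and \eqref{eq:U-stratum} restricts to
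\begin{equation*}
\widetilde{\UUU}^\delta_\kappa \cong B_\kappa \times N_\kappa \times \prod_{c \, = \, 1}^\ell \{ y \in U(D_c(\kappa)) \,:\, \|y\| < \delta \}.
\end{equation*}
The positive reals act on $U(D_c(\kappa))$ by
\begin{equation*}
Y_c \mapsto \omega_c + t (Y_c - \omega_c), \qquad v_{c,r} \mapsto t^{-\lambda^{(c)}_r} v_{c,r}.
\end{equation*}
This action commutes with $T$. It multiplies the coordinate $z_{c,r,s,j}$ in \eqref{eq:coordinates} by $t^{\lambda^{(c)}_s - j}$, so $\|t \cdot y\| = t \|y\|$.
Let $t(y) := \min(1, \delta/(2\|y\|))$, read as $1$ when $\|y\| = 0$.
The maps $y \mapsto (1 - \theta + \theta \, t(y)) \cdot y$ for $0 \leq \theta \leq 1$ show that the inclusion of $\{ \|y\| < \delta \}$ into $U(D_c(\kappa))$
is a $T$-equivariant homotopy equivalence.
By Theorem~\ref{thm:sw-basis}, the family $\MMM(\bD(\kappa))$ is a $\ZZ$-basis of $H_T^*(\widetilde{\UUU}^\delta_\kappa)$.

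The union $\bigcup_{\kappa' \geq \kappa} \widetilde{\UUU}^\delta_{\kappa'}$ is an open subset of the manifold $\widetilde{\UUU}^\delta$.
It contains $\widetilde{\UUU}^\delta_\kappa$ as a closed submanifold, whose class is the restriction of $\gamma_\kappa$.
By \eqref{eq:gysin} and descending induction on $\kappa$, the members of $\mathcal{B}$ indexed by $\kappa' \geq \kappa$ restrict to a basis of the equivariant cohomology of this union.
Thus $\mathcal{B}$ restricts to a basis of $H_T^*(\widetilde{\UUU}^\delta) = H^*(\UUU^\delta)$ for every small $\delta$.

By properness, the $\UUU^\delta$ form a fundamental system of neighborhoods of $\Hess(X,h)$ in $\UUU$.
A closed subvariety is a neighborhood deformation retract, so $H^*(\Hess(X,h)) = \varinjlim_\delta H^*(\UUU^\delta)$. This completes Step 2.

\medskip
A homomorphism of abelian groups which sends a spanning family to a basis is an isomorphism, and the family is then a basis.
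This proves the theorem for the flow-up family $\{\gamma_\kappa\}$.
For any other flow-up family, Lemma~\ref{lem:flow-up} gives $\varphi_\kappa - \gamma_\kappa \in \sum_{\kappa' < \kappa} S \gamma_{\kappa'}$.
By the description of $M_{\kappa'}$ in Step 1, the family in the statement is related to $\mathcal{B}$ by a unitriangular integer matrix.
\end{proof}

\begin{remark}
\label{rmk:presentation}
The coefficients in an expansion $\varphi = \sum_\kappa c_\kappa \varphi_\kappa$ are computed by the recursion
\begin{equation*}
c_\kappa = \frac{1}{\beta_\kappa} \Big( \varphi(\kappa) - \sum_{\kappa' \, > \, \kappa} c_{\kappa'} \, \varphi_{\kappa'}(\kappa) \Big).
\end{equation*}
So $H^*(\Hess(X,h);\ZZ)$ has a finite presentation with generators $x_i$ and $\varphi_\kappa$.
The relations express $1$ and the products $\varphi_\kappa \varphi_{\kappa'}$ by their expansions, and set to zero the expansions of the transfers in
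Definition~\ref{def:st}, applied to the bases of Proposition~\ref{prop:free-basis}.
\end{remark}

\subsection{Consequences and examples}
If $\lambda \leq \nu$ in dominance order, then $t_m(\lambda) \geq t_m(\nu)$ for all $m$. Theorem~\ref{thm:main} therefore implies the following.

\begin{corollary}
\label{cor:dominance}
Let $X$ and $X'$ have Jordan types $\blam$ and $\bm{\nu}$, with $|\lambda^{(c)}| = |\nu^{(c)}|$ and $\lambda^{(c)} \leq \nu^{(c)}$ for all $c$.
Then $H^*(\Hess(X',h);\ZZ)$ is a quotient ring of $H^*(\Hess(X,h);\ZZ)$.
In particular, the ring depends only on $h$ and the Jordan type, and not on the eigenvalues.
\end{corollary}

If $X$ is diagonalizable, only the transfers with $m = 0$ contribute. The ideal is then generated by the functions $\kappa \mapsto e_d(K_c(\kappa))$ for $d > 0$.
When the eigenvalues are distinct, this is the description in \cite{TymGKM} after a change of variables.
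At the other extreme, a single eigenvalue gives $\Der_\mu(h) = S$.

\begin{corollary}
\label{cor:nilpotent}
If $X$ is nilpotent of type $\lambda$, then $H^*(\Hess(X,h);\ZZ)$ is the quotient of $S$ by the polynomials
\begin{equation*}
\sum_{\ba \ \mathrm{admissible}} w_J(x_\ba) \cdot e_d([n] - \{a_1, \dots, a_m\}) \qquad (J \subseteq [n], \ \ m = |J|, \ \ d > t_m(\lambda)).
\end{equation*}
\end{corollary}

For $h(j) = j$, these polynomials are related unitriangularly to Tanisaki's generators \cite{Tanisaki}.
For $\lambda = (n)$, those with $m = d = 1$ agree with the generators in \cite{AHHM, AHMMS}, up to sign and multiples of $e_1([n])$.
Our last example mixes the two extremes.

\begin{example}
\label{ex:mixed}
Let $n = 3$, $h = (2,3,3)$, and $\blam = ((2),(1))$.
Write an element of $\Der_{(2,1)}(h)$ as a triple, whose $i^{th}$ entry is its value on the coloring with $\kappa(i) = 2$.
An $S$-basis is given by
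\begin{equation*}
1, \qquad y := (x_1 - x_2, 0, 0), \qquad y' := (0, 0, x_3 - x_2),
\end{equation*}
and we have $yy' = 0$, $y^2 = (x_1 - x_2) y$, and $y'^2 = (x_3 - x_2) y'$.
The transfers with $m = 0$ generate the same ideal as $t := (x_1,x_2,x_3) = x_2 + y + y'$, $e_1([3])$, and $e_2([3])$.
Let $\psi(\kappa,A)$ be $x_2 - x_1$ if $A = \{1\}$ and $0$ otherwise. Then $\ccc_{1,1,1}(\psi) = (x_2 - x_1 + y)(e_1([3]) - t - x_1)$.
After eliminating $x_2$ and $y'$, these relations define the ring
\begin{equation*}
\ZZ[x_1,x_3,y] \big/ \big( x_1 y, \ \ x_3(x_1 + x_3 - y), \ \ y(x_1 + x_3 - y), \ \ x_1^2 + x_1 x_3 + x_3^2, \ \ 2x_1^2 + x_1 x_3 \big).
\end{equation*}
It is spanned by $1, x_1, x_3, y, x_1^2$. The basis in Theorem~\ref{thm:basis} has $2 + 1 + 2 = 5$ elements, so this ring is $H^*(\Hess(X,h);\ZZ)$.
The class $y$ is not a polynomial in the $x_i$. Omitting the last relation gives the ring for $X = \mathrm{diag}(0,0,1)$.
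\end{example}

\section{Conclusion}
\label{Conclusion}

The presentation in Remark~\ref{rmk:presentation} is uniform in $X$ and $h$, but it is far from minimal.
For instance, when $h = (n, \dots, n)$ the classes $x_i$ already generate the ring, whatever the value of $\mu$.

\begin{question}
What is a minimal set of generators for the $S$-algebra $\Der_\mu(h)$? Which transfers are needed to generate $\ccc_{\blam,h}$?
\end{question}

Southwest arrangements were introduced in \cite{ACKMR} to study the superspace coinvariant ring,
which is the algebra of K\"ahler differential forms on $H^*(\Fl_n;\QQ)$. It is natural to ask whether the present generalization can be fed back into that setting.

\begin{question}
Do southwest data give a basis for the K\"ahler differential forms on $\ST(\blam,h) \otimes \QQ$?
\end{question}

\section{Appendix: Proof of Lemma~\ref{lem:Psi}}
\label{Appendix}

For a coloring $\chi \in \Col(\mu^-)$ of $[m]$, put $F(\chi;z) := \psi(\chi)(z) \cdot w_J(z)$.
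The summand of \eqref{eq:Psi} indexed by $\ba$ is $F(\kappa \circ \ba; x_\ba)$.
Fix $a < b$ in $[n]$. All congruences below are modulo $x_a - x_b$, in the localization of $S$ at this prime.

Let $\ba'$ be obtained from $\ba$ by applying the transposition $(a\,b)$ to each entry.
Call $\ba$ {\em linked} if $a$ and $b$ both occur in it, in either order, at positions $r < s \leq h_J(r)$.
If $\ba$ is not linked, then $w_J(x_\ba)$ has no pole along $x_a = x_b$. If $\ba$ is linked, the pole is at most simple.
We use the following observation several times.
\begin{quote}
$(\ast)$ Suppose $\ba$ is admissible and $\ba'$ is not. Then $a = a_r$ for some $r$ with $a \leq j_r < b$.
If moreover $\ba$ is linked or $a \sim b$, the numerator of \eqref{eq:weight} contains the factor $x_b - z_r$.
\end{quote}
The first statement holds because replacing $b$ by $a$ never destroys admissibility. For the second we need $b \leq h(j_r)$.
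If $a \sim b$, then $b \leq h(a) \leq h(j_r)$. If $\ba$ is linked, then $b = a_s$ with $s > r$, since $j_s \geq b > j_r$.
Hence $b \leq j_s \leq h(j_r)$.

\medskip
\noindent {\em Polynomiality.}
Only linked sequences can contribute a pole along $x_a = x_b$ to $\Psi_J(\psi)(\kappa)$. Let $\ba$ be admissible and linked at positions $r < s$.
If $\ba'$ is not admissible, the pole is cancelled by the factor in $(\ast)$.
If $\ba'$ is admissible, then $\kappa \circ \ba' = \kappa \circ \ba \circ (r\,s)$.
The values of $\psi$ at these two colorings are congruent modulo $z_r - z_s$, so the summands for $\ba$ and $\ba'$ have opposite residues.
Thus $\Psi_J(\psi)(\kappa)$ has no pole along any $x_a = x_b$.
Its denominator is a product of such primes of $S$, so it lies in $S$.

\medskip
\noindent {\em Congruences.}
Now assume $a \sim b$ and put $\kappa' := \kappa \circ (a\,b)$.
We show that $\Psi_J(\psi)(\kappa) \equiv \Psi_J(\psi)(\kappa')$ by comparing the unlinked and the linked summands separately.

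\medskip
{\bf Case 1:} {\em Unlinked sequences.}

The map $\ba \mapsto \ba'$ is a bijection from the unlinked orderings of $J_{\ell-1}(\kappa)$ to those of $J_{\ell-1}(\kappa')$.
Since $\kappa' \circ \ba' = \kappa \circ \ba$, we have $F(\kappa \circ \ba; x_\ba) \equiv F(\kappa' \circ \ba'; x_{\ba'})$.
If exactly one of $\ba$ and $\ba'$ is admissible, its summand is $\equiv 0$ by $(\ast)$.
So the unlinked parts of the two sums are congruent.

\medskip
{\bf Case 2:} {\em Linked sequences.}

These occur only if $a, b \in J_{\ell-1}(\kappa)$, and then $J_{\ell-1}(\kappa) = J_{\ell-1}(\kappa')$.
For an ordering $\ba$ linked at positions $r < s$, put
\begin{equation*}
G_\ba(z) := F(\kappa \circ \ba; z) - F(\kappa' \circ \ba; z) = \big( \psi(\kappa \circ \ba) - \psi(\kappa \circ \ba \circ (r\,s)) \big)(z) \cdot w_J(z).
\end{equation*}
The first factor on the right is divisible by $z_r - z_s$, so $G_\ba$ has no pole along $z_r = z_s$. Also, $G_{\ba'} = -G_\ba$.
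The linked parts of the two sums differ by $\sum_\ba G_\ba(x_\ba)$, summed over the admissible linked orderings.
If $\ba$ and $\ba'$ are both admissible, together they contribute $G_\ba(x_\ba) - G_\ba(x_{\ba'}) \equiv 0$.
If only $\ba$ is admissible, then $G_\ba(x_\ba) \equiv 0$ because of the factor in $(\ast)$.

\medskip
Hence $x_a - x_b$ divides $\Psi_J(\psi)(\kappa) - \Psi_J(\psi)(\kappa')$ in the localization, and therefore in $S$. \qed

\end{document}
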